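\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Compressed Sensing with Adversarial Sparse Noise\\ up to the Singleton Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many linear measurements a polynomial time algorithm needs to estimate $w^*\in\R^n$ stably, when an adversary replaces an $\eta$ fraction of the $m$ responses and adds dense noise $d$ to the rest. No algorithm can succeed unless $n\le(1-2\eta)m$. We construct measurement matrices for which $n\le(1-2\eta-\eps)m$ is enough, for every $\eta<1/2$, with error $O_\eps(\norm{d}_1/m)$. For $k$-sparse $w^*$ we need $O(k\log(en/k)/(1-2\eta))$ measurements. When $k$ is proportional to $n$ we need only $(2+\eps)k/(1-2\eta)$, and the constant $2$ is optimal.

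To our knowledge, the only efficient decoders previously known to approach this limit were of Reed--Solomon type, and these amplify the noise exponentially. L1 regression is stable, but with Gaussian measurements it fails beyond $\eta\approx0.239$ however large $m$ is.

Our measurements are values of meromorphic functions on a Riemann surface, obtained by sewing spheres together along an expander graph. The decoder computes one singular vector, discards the responses at which this vector is small, and runs L1 regression on the others.
\end{abstract}

\section{Introduction}

Suppose that a vector is observed through linear measurements, most of which are slightly inaccurate and some of which are arbitrarily wrong. How many measurements are needed to estimate it efficiently? Cand\`es and Tao~\cite{CT05} studied this question as the real-valued analogue of decoding a linear code. For sparse vectors it is the basic problem of compressed sensing with outliers. The observations are
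\begin{equation}\label{eq:model}
y=Xw^*+\zeta+d,
\end{equation}
where $X\in\R^{m\times n}$ is the measurement matrix, $\zeta$ has at most $s=\eta m$ nonzero entries, and $d$ is arbitrary. An adversary chooses $w^*$, $\zeta$ and $d$ after seeing $X$. We scale $X$ like a matrix of $N(0,1)$ entries. A decoder is \emph{stable} if its error is $O(\norm{d}_1/m)$, with a constant that does not grow with the dimensions.

Even when $d=0$ and computation is free, recovery requires
\begin{equation}\label{eq:singleton}
n+2s\le m.
\end{equation}
This is the Singleton bound of coding theory. Reed--Solomon codes over the reals meet it and can be decoded efficiently, but they are exponentially sensitive to $d$. Convex programs are stable, but fall well short of~\eqref{eq:singleton}. Karmalkar and Price~\cite{KP19} showed that L1 regression with Gaussian $X$ is stable for $\eta<\eta_0\approx0.239$, using $O(k\log(en/k))$ measurements when $w^*$ is $k$-sparse, and that it fails for $\eta>\eta_0$. They asked whether polynomial time is enough to handle every $\eta<1/2$.

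We show that if we may choose the matrix, then efficiency and stability together cost an arbitrarily small fraction of the measurements. Every $\eta<1/2$ can be handled, and at the optimal rate.

\begin{theorem}[Dense Case]\label{thm:dense}
For every $\eps>0$ there is a constant $C$ with the following property. Let $m\ge C$ and
\[
n+2s\le(1-\eps)m.
\]
In randomized polynomial time one can construct a matrix $X\in\R^{m\times n}$ with $X^TX=mI$, together with a polynomial time decoder. With probability $1-e^{-m/C}$ over the construction, for every $y=Xw^*+\zeta+d$ with $\norm{\zeta}_0\le s$ the decoder returns $\wh w$ with
\[
\norm{\wh w-w^*}_2\le C\,\frac{\norm{d}_1}{m}.
\]
The construction can be made deterministic if the factor $C$ in this bound is replaced by $(\log m)^{C\log\log\log m}$.
\end{theorem}

For example, $m=2n$ measurements handle every $\eta<1/4$. This is more than L1 regression tolerates with any number of Gaussian measurements.

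Theorem~\ref{thm:dense} can be used to protect the measurements of any compressed sensing scheme. Let $\sigma_k(w)$ denote the $\ell_1$ distance from $w$ to the nearest $k$-sparse vector.

\begin{theorem}[Sparse Case]\label{thm:sparse}
There is an absolute constant $C_0$, and for every $\eps>0$ a constant $C$, with the following property. Let $m,n\ge C$ and $1\le k\le n$. Let $m_0$ be either $\lceil C_0k\log(en/k)\rceil$ or $\lceil2k+\eps n\rceil$, and suppose that
\[
m_0+2s\le(1-\eps)m.
\]
In randomized polynomial time one can construct $X\in\R^{m\times n}$ and a polynomial time decoder such that the following holds with probability $1-O(e^{-m_0/C})$. Every $k$-sparse $v$ has $\norm{Xv}_2\le2\sqrt m\norm{v}_2$, and for every $y=Xw^*+\zeta+d$ with $\norm{\zeta}_0\le s$,
\begin{equation}\label{eq:sparse}
\norm{\wh w-w^*}_2\le C\left(\frac{\norm{d}_1}{m}+\frac{\sigma_k(w^*)}{\sqrt k}\right).
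\end{equation}
\end{theorem}

The first choice of $m_0$ gives $m=O(k\log(en/k)/(1-2\eta))$ for every fixed $\eta<1/2$. For $k$ proportional to $n$, the second brings $m$ arbitrarily close to $2k/(1-2\eta)$. The latter appears to be new even without corruptions: $(2+\eps)k$ measurements suffice for stable, efficient recovery of all $k$-sparse vectors. Neither decoder needs a bound on $d$ or on $w^*$.

\paragraph*{Tightness and scope.}
Section~\ref{sec:lower} shows that the terms $n$, $2k$ and $2s$ in these theorems cannot be reduced, and that the term $k\log(en/k)$ has the right order for a given $C$. Our results have two limitations. The matrices are designed, so we answer the question of~\cite{KP19} in the setting where $X$ may be chosen, and say nothing about i.i.d.\ Gaussian $X$. Also, $C$ grows very quickly as $\eps\to0$, and we have not tried to control it.

\subsection{Proof outline}

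We first recall the Welch--Berlekamp decoder~\cite{WB86}, with $d=0$. Let $f=Xw^*$ be the vector of values of a polynomial of degree less than $n$. The decoder finds a nonzero polynomial $g$ of degree at most $s$, and a polynomial $q$ of degree less than $n+s$, with $y_ig_i=q_i$ for all $i$. Then $q-fg$ vanishes at the $m-s\ge n+s$ uncorrupted points, so it is zero. Hence $(y_i-f_i)g_i=0$ everywhere, and the corruptions lie among the zeros of $g$.

With dense noise, $q-fg$ is only small at the uncorrupted points. We therefore need the following property:
\begin{quote}
\emph{A function that is small at somewhat more points than its degree is small at most points.}
\end{quote}
For polynomials this fails by an exponential factor. A polynomial of degree $\Theta(m)$ can be $e^{\Theta(m)}$ times larger on one interval than on another.

The failure comes from the geometry of the Riemann sphere, so we change the surface. Take $N=\Theta(\eps m)$ spheres, join them by tubes along the edges of an expander, and place $B=m/N$ sample points on each sphere. In place of polynomials, use meromorphic functions with one pole of bounded order on each sphere. These multiply as polynomials do. The tubes cost only $O(N)$ dimensions, which is the usual loss in algebraic geometry codes.

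For such a function, consider $u=\log|f|$, corrected near the poles. Its Laplacian is bounded below by a constant, and the expander gives the surface a constant spectral gap. These two facts force $u$ to be within $O(1)$ of its median on most of the surface. It follows that almost every sample point is surrounded by a small circle on which $|f|$ is not much below its median. If $f$ is far smaller at the sample point, then it has a true zero inside that circle. The number of true zeros is at most the degree, and this proves the property.

The property controls most coordinates rather than all of them. So the Welch--Berlekamp step leaves a small fraction of the corruptions undetected. We remove these by L1 regression, after intersecting our function spaces with an almost Euclidean subspace of small codimension.

\subsection{Related Work}

\paragraph*{Decoding by linear programming.}
Cand\`es and Tao~\cite{CT05} proved that L1 regression corrects a constant fraction of errors at constant rate. Rudelson and Vershynin~\cite{RV05} obtained redundancy $m-n=O(s\log(m/s))$, and Cand\`es and Randall~\cite{CR08} allowed dense noise. Dwork, McSherry and Talwar~\cite{DMT07} found the threshold $\eta_0$ for Gaussian matrices. The work closest to ours is~\cite{KP19}, which extends that threshold to sparse signals and to the error bound $O(\norm{d}_1/m)$. The last step of our analysis is their argument for L1 regression.

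\paragraph*{Robust regression.}
When the design is random and cannot be chosen, hard thresholding tolerates a small constant fraction of adversarial responses~\cite{BJK15}. Optimal rates and computational barriers for contaminated responses are studied in~\cite{DGK26}. Algorithms for list-decodable regression~\cite{KKK19,RY20} handle even a majority of outliers, with a number of samples that is a large power of $n$.

\paragraph*{Codes over the reals.}
Prony's method and codes based on the discrete Fourier transform~\cite{Wol83} meet~\eqref{eq:singleton}. They are unstable because large contiguous submatrices of the Fourier matrix are exponentially ill-conditioned~\cite{Bar22}. Roth~\cite{Rot20} studies real codes that locate outlying errors in the presence of small ones. Gaussian matrices remain well conditioned after any deletion that leaves $(1+\eps)n$ rows, provided $m=O(n)$~\cite{FM12,Wan18}. They can therefore be decoded stably near the Singleton bound by exhaustive search. Our contribution is to achieve this in polynomial time.

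\paragraph*{Optimal rates in other models.}
Spatially coupled matrices attain the information-theoretic number of measurements when the signal is drawn from a known distribution~\cite{DJM13}. Our guarantees hold for all signals and corruptions at once. Over finite alphabets, expander codes approach the Singleton bound~\cite{GI05} by treating a long block of field elements as one symbol. That does not help here, since the adversary can corrupt one number in every block.

\paragraph*{Curves and spectral gaps.}
Codes from algebraic curves are due to Goppa~\cite{Gop81}. Our first decoding step is a least squares version of the standard error-locator method for these codes~\cite{SV90,Pel92}. Surfaces modeled on graphs inherit a spectral gap from them~\cite{Bus78,Bro86}. A spectral gap is known to constrain meromorphic functions: it gives a lower bound on their degree~\cite{YY80,Abr96}. It also implies exponential concentration~\cite{GM83}. Our main lemma draws on both ideas. Sewing spheres is classical~\cite{Fay73}, and solving the sewing equations by a convergent series appears, for example, in~\cite{GKN19}. We are not aware of an earlier use of these tools to obtain numerically stable codes.

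\section{Definitions and notation}\label{sec:notation}

For $f,g\in\R^m$ we write $fg$ for the coordinatewise product and $f_I$ for the restriction to $I\subset[m]$. For $p>0$ let
\[
|f|_p=\Big(\frac1m\sum_{i=1}^m|f_i|^p\Big)^{1/p}.
\]
If $p\le1$, then $|f+g|_p^p\le|f|_p^p+|g|_p^p$ and $|f|_p\le\norm{f}_2/\sqrt m$.

\begin{definition}
A subspace $V\subset\R^m$ is \emph{$(r,p,C)$-robust} if the following holds for all $f\in V$ and $\tau\ge0$: if $|f_i|\le\tau$ for more than $r$ indices $i$, then $|f|_p\le C\tau$.
\end{definition}

\begin{definition}
For $0<\kappa\le1$, a subspace $V\subset\R^m$ is \emph{$\kappa$-spread} if $\norm{f}_1\ge\kappa\sqrt m\norm{f}_2$ for all $f\in V$.
\end{definition}

We use two known constructions.

\begin{fact}\label{fact:spread}
Fix $\gamma\in(0,1)$ and let $m$ be large.
\begin{enumerate}
\item \textup{\cite{Kas77,GG84}} A uniformly random subspace of $\R^m$ of codimension $\lfloor\gamma m\rfloor$ is $\kappa$-spread with probability $1-e^{-\Omega_\gamma(m)}$, where $\kappa>0$ depends only on $\gamma$.
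\item \textup{\cite{GLR10}} In deterministic polynomial time one can construct a $\kappa$-spread subspace of $\R^m$ of codimension at most $\gamma m$, with $1/\kappa\le(\log m)^{O_\gamma(\log\log\log m)}$.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{MSS18,Coh16}]\label{fact:graph}
For every large even $N$ one can construct, in deterministic polynomial time, a $3$-regular bipartite multigraph on $N$ vertices with second eigenvalue at most $2\sqrt2$. In particular, every $x\in\R^N$ with mean $\bar x$ satisfies
\[
\sum_v(x_v-\bar x)^2\le6\sum_{\text{edges }vv'}(x_v-x_{v'})^2.
\]
\end{fact}

Running times count arithmetic operations on real numbers. We treat singular vectors, convex programs and the series of Appendix~\ref{app:functions} as computed exactly, and comment on finite precision at the end of Section~\ref{sec:main}.

\section{Robustness of functions on an expanding surface}\label{sec:surface}

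Fix an integer $B\ge6$, let $N$ be large and even, and put $m=BN$. Let $t\in(0,1/10]$ be a small constant, depending only on $B$, which is chosen in Appendix~\ref{app:functions}. Throughout this section, constants and the notation $\lesssim$ may depend on $B$, but never on $N$.

\paragraph*{The surface.}
Take the graph of Fact~\ref{fact:graph} and split its edges into three perfect matchings, numbered $1,2,3$. Let $\Xi=\{\pm4\ii,\pm8\ii,\pm12\ii\}\subset\C$. For a vertex $v$ and $\xi=\pm4c\ii$, let $v^\xi$ be the partner of $v$ in matching $c$. For each vertex take a copy $\Omega_v$, called a \emph{sheet}, of the sphere with six holes
\[
\Omega=(\C\cup\{\infty\})\setminus\bigcup_{\xi\in\Xi}\{|z-\xi|\le t\}.
\]
For every $v$, every $\xi\in\Xi$ and every $x$ with $t<|x|<1$, identify
\begin{equation}\label{eq:sew}
\xi+x\in\Omega_v\qquad\text{with}\qquad\xi+t/x\in\Omega_{v^\xi}.
\end{equation}
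This amounts to cutting out the discs of radius $\sqrt t$ and sewing the boundary circles together in pairs. The transition maps are holomorphic and the graph is connected. So the result is a compact connected Riemann surface $M$, and each of its points lies in one or two sheets.

\paragraph*{The functions.}
For a function $f$ on $M$, let $f_v$ be its restriction to $\Omega_v$. Let $L_a$ be the real vector space of meromorphic functions $f$ on $M$ such that
\begin{itemize}
\item the only poles of $f$ are at the points $\infty\in\Omega_v$, and each has order at most $a$;
\item $f_v(\bar z)=\overline{f_v(z)}$ for all $v$ and $z$.
\end{itemize}
The \emph{sample points} are the points $1,2,\dots,B$ of each sheet. We index them by $[m]$. Functions in $L_a$ are real at these points, and we let $\cC_a\subset\R^m$ be the space of their vectors of values. By definition,
\begin{equation}\label{eq:product}
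f\in\cC_a,\ g\in\cC_b\quad\Longrightarrow\quad fg\in\cC_{a+b}.
\end{equation}
A nonzero meromorphic function on a compact connected Riemann surface has as many zeros as poles. So a nonzero $f\in L_a$ has at most $aN$ zeros. For $a<B$ it is therefore determined by its values $f_1,\dots,f_m$ at the sample points, and we use the same letter for the function and the vector.

The next lemma is proved in Appendix~\ref{app:functions}.

\begin{lemma}\label{lem:dim}
For $5\le a<B$ the space $\cC_a$ has dimension $(a-2)N$. The orthogonal projection onto it can be computed to within $2^{-L}$ in time polynomial in $m$ and $L$.
\end{lemma}

Let $A_v$ be spherical area on $\Omega_v$, scaled to have total mass $1$. Let $A=\sum_vA_v$, so that $A(M)=N$. For a Lipschitz function $T$ on $M$ let $\cD(T)=\int_M|\nabla T|^2$ be its Dirichlet energy. This integral is conformally invariant, so it can be computed with Lebesgue measure in any holomorphic coordinates. Expansion enters only through the following lemma, proved in Appendix~\ref{app:poincare}.

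\begin{lemma}[Poincar\'e Inequality]\label{lem:poincare}
If $T:M\to\R$ is Lipschitz and $A\{T=0\}\ge N/2$, then $\int T^2\,dA\lesssim\cD(T)$.
\end{lemma}

We will apply it to truncations of $\log|f|$. To cancel the poles, fix a smooth function $\varphi:\C\to\R$ with $\varphi(z)=0$ for $|z|\le B+13$ and $\varphi(z)=\log|z|$ for $|z|\ge B+14$. It vanishes wherever two sheets overlap. Using it on every sheet therefore defines a function $\varphi$ on $M$, away from the points at infinity.

\begin{lemma}\label{lem:energy}
Let $a<B$, let $f\in L_a$ be nonzero, and put $u=\log|f|-a\varphi$. For $\alpha\in\R$ and $\lambda>0$, the function $T_{\alpha,\lambda}=\min\{\max\{u-\alpha,0\},\lambda\}$ is Lipschitz on $M$, and
\[
\cD(T_{\alpha,\lambda})\lesssim\lambda\cdot A\{u>\alpha\}.
\]
\end{lemma}

\begin{proof}
Near $\infty\in\Omega_v$ we have $u=\log|z^{-a}f_v(z)|$, and $z^{-a}f_v(z)$ is holomorphic there. Thus $u$ is smooth on $M$ apart from finitely many points, at which it tends to $-\infty$. The function $T=T_{\alpha,\lambda}$ vanishes near these points, so it is Lipschitz.

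Away from these points, $\Delta u=-a\Delta\varphi$ on the rings $B+13\le|z|\le B+14$, and $\Delta u=0$ elsewhere. On the rings, $a|\Delta\varphi|$ is bounded and Lebesgue measure is comparable to $A$. Almost everywhere $\nabla T$ equals either $\nabla u$ or $0$. Since $M$ has no boundary, Green's formula gives
\[
\cD(T)=\int_M\nabla T\cdot\nabla u=-\int_MT\,\Delta u\lesssim\int_MT\,dA\le\lambda\cdot A\{u>\alpha\}.\qedhere
\]
\end{proof}

We can now prove the property described in the outline.

\begin{lemma}[Main Lemma]\label{lem:main}
There are $p\in(0,1]$ and $C_1\ge1$, depending only on $B$, such that $\cC_a$ is $((a+1)N,\,p,\,C_1)$-robust for every $a<B$.
\end{lemma}

\begin{proof}
Let $f\in L_a$ be nonzero, and define $u$ and $T_{\alpha,\lambda}$ as in Lemma~\ref{lem:energy}. Robustness is invariant under scaling, so we may scale $f$ to make $0$ a median of $u$:
\[
A\{u\le0\}\ge N/2\qquad\text{and}\qquad A\{u\ge0\}\ge N/2.
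\]
Let $D_i$ be the open disc of radius $1/2$ around the $i$th sample point. These discs are disjoint subsets of $M$. On each of them $f$ is holomorphic, $u=\log|f|$, and $A$ is comparable to Lebesgue measure. We will show that $|f|_p$ is at most a constant, and that all but $(a+1)N$ of the $|f_i|$ are at least a constant.

\emph{Large values.} For $\alpha\ge0$ the function $T_{\alpha,\lambda}$ vanishes on $\{u\le0\}$. By Lemmas~\ref{lem:poincare} and~\ref{lem:energy}, there is a constant $K\ge1$ with
\[
\lambda^2A\{u>\alpha+\lambda\}\le\int T_{\alpha,\lambda}^2\,dA\le K\lambda\,A\{u>\alpha\}.
\]
Taking $\lambda=2K$ gives $A\{u>\alpha+2K\}\le\frac12A\{u>\alpha\}$. Hence $A\{u>2Kj\}\le2^{-j}N$ for all integers $j\ge0$. With $p=1/(4K)$,
\[
\int e^{pu}\,dA\le N+\sum_{j\ge0}e^{(j+1)/2}\,2^{-j}N\lesssim N.
\]
The function $|f|^p$ is subharmonic on $D_i$, so $|f_i|^p$ is at most its average over $D_i$. Summing over $i$ gives $\sum_i|f_i|^p\lesssim N$, and so
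\begin{equation}\label{eq:upper}
|f|_p\lesssim1.
\end{equation}

\emph{Small values.} For $\lambda>0$ let $U=\lambda-T_{-\lambda,\lambda}$. This function takes values in $[0,\lambda]$ and vanishes on $\{u\ge0\}$. It is less than $\lambda$ exactly where $u>-\lambda$. The same two lemmas give
\[
\int U^2\,dA+\cD(U)\lesssim\lambda N.
\]
Let $\Gamma_{i,\rho}$ be the circle of radius $\rho\in(1/4,1/2)$ around the $i$th sample point. The maximum of $U^2$ on this circle exceeds its average by at most $\int_{\Gamma_{i,\rho}}2U|\nabla U|$. Hence
\[
\max_{\Gamma_{i,\rho}}U^2\lesssim\int_{\Gamma_{i,\rho}}\big(U^2+|\nabla U|^2\big).
\]
Let $\mu_i$ be the infimum of the left side over $\rho$. Integrating over $\rho$ and summing over $i$, we get $\sum_i\mu_i\le K'\lambda N$ for a constant $K'$ that does not depend on $\lambda$. Now take $\lambda=K'$. Then at most $N$ indices have $\mu_i\ge\lambda^2$.

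For every other index there is a circle $\Gamma_{i,\rho}$ on which $U<\lambda$, that is, $|f|>e^{-K'}$. By the minimum modulus principle, either $|f_i|>e^{-K'}$ or $f$ has a zero in $D_i$. The second case occurs for at most $aN$ indices. In total, at most $(a+1)N$ indices have $|f_i|\le e^{-K'}$.

So if more than $(a+1)N$ indices have $|f_i|\le\tau$, then $\tau>e^{-K'}$. By~\eqref{eq:upper}, $|f|_p\lesssim\tau$.
\end{proof}

\section{Proof of main theorem}\label{sec:main}

We prove a stronger statement, in which the error depends only on a quantile of the noise.

\begin{theorem}\label{thm:quantile}
Let $m=BN$ be as in Section~\ref{sec:surface}, and suppose that $n\ge1$ and
\begin{equation}\label{eq:budget}
n+2s+13N\le m.
\end{equation}
Given a $\kappa$-spread subspace $\cK\subset\R^m$ of codimension at most $N$, one can construct in polynomial time a matrix $X\in\R^{m\times n}$ with $X^TX=mI$ and a polynomial time decoder with the following property. For all $y$, $w^*$ and $\tau\ge0$, if $|y_i-(Xw^*)_i|\le\tau$ for all but $s$ indices, then
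\[
\norm{\wh w-w^*}_2\le(2/\kappa)^{C_B}\,\tau,
\]
where $C_B$ depends only on $B$.
\end{theorem}

\paragraph*{The matrix.}
Let $a=\lceil n/N\rceil+4$ and $b=\lfloor s/N\rfloor+5$. Then $a,b\ge5$ and $(a+b)N\le n+s+10N$. So by~\eqref{eq:budget},
\begin{equation}\label{eq:count}
(a+b+3)N+s\le m.
\end{equation}
In particular $a+b<B$. By Lemma~\ref{lem:dim},
\[
\dim(\cC_a\cap\cK)\ge(a-3)N\ge n\qquad\text{and}\qquad\dim(\cC_b\cap\cK)\ge(b-3)N>s.
\]
Let the columns of $X$ be any $n$ orthogonal vectors of length $\sqrt m$ in $\cC_a\cap\cK$.

\paragraph*{The decoder.}
\begin{enumerate}
\item Find $g\in\cC_b\cap\cK$ with $\norm{g}_2=\sqrt m$, and $q\in\cC_{a+b}$, that minimize $\norm{yg-q}_2$.
\item Discard the $(b+1)N$ indices with the smallest $|g_i|$. Let $I$ be the set of remaining indices.
\item Return $\wh w=\argmin_w\norm{(y-Xw)_I}_1$.
\end{enumerate}
In step 1 the best $q$ is the projection of $yg$ onto $\cC_{a+b}$, so $yg-q$ is a linear function of $g$. The optimal $g$ is a bottom singular vector of this linear map. Step 3 is a linear program.

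The analysis uses the following consequence of the Main Lemma. Put $\beta=(\kappa/2)^{1+2/p}/(2C_1)$.

\begin{lemma}\label{lem:small}
Let $c<B$, and let $f\in\cC_c\cap\cK$ have $\norm{f}_2=\sqrt m$. Then at most $(c+1)N$ indices have $|f_i|\le\beta$.
\end{lemma}

\begin{proof}
Let $J=\{i:|f_i|\ge\kappa/2\}$. By the Cauchy--Schwarz inequality, $\kappa m\le\norm{f}_1\le\kappa m/2+\sqrt{|J|m}$. So $|J|\ge(\kappa/2)^2m$, and $|f|_p\ge(\kappa/2)^{1+2/p}>C_1\beta$. The claim now follows from Lemma~\ref{lem:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantile}]
Let $f=Xw^*\in\cC_a$ and $S=\{i:|y_i-f_i|>\tau\}$, so that $|S|\le s$.

We first bound the minimum in step 1. Since $\dim(\cC_b\cap\cK)>s$, this space contains a vector $g^*$ of length $\sqrt m$ that vanishes on $S$. By~\eqref{eq:product}, the pair $(g^*,fg^*)$ is feasible. Therefore
\begin{equation}\label{eq:residual}
\norm{yg-q}_2\le\norm{(y-f)g^*}_2\le\tau\sqrt m.
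\end{equation}

Next let $h=q-fg$, which lies in $\cC_{a+b}$ by~\eqref{eq:product}. We have
\begin{equation}\label{eq:h}
h=(q-yg)+(y-f)g.
\end{equation}
Restricted to the complement of $S$, each term on the right has $\ell_2$ norm at most $\tau\sqrt m$. So at most $m/B=N$ indices outside $S$ have $|h_i|>2\sqrt B\tau$. Hence at least $m-s-N$ indices have $|h_i|\le2\sqrt B\tau$. By~\eqref{eq:count} this number exceeds $(a+b+1)N$, and Lemma~\ref{lem:main} gives $|h|_p\le2C_1\sqrt B\tau$. This bound includes the coordinates in $S$. Using~\eqref{eq:residual} and~\eqref{eq:h} again,
\[
|(y-f)g|_p^p\le|yg-q|_p^p+|h|_p^p\le(C_2\tau)^p,
\]
where $C_2$ depends only on $B$.

By Lemma~\ref{lem:small}, every $i\in I$ has $|g_i|>\beta$. It follows that
\[
\frac1m\sum_{i\in I}|y_i-f_i|^p\le(C_2\tau/\beta)^p.
\]
Put $\delta=(\beta/(4B))^2$ and $\tau'=C_2\tau/(\beta\delta^{1/p})$. By Markov's inequality, the set
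\[
J=\{i\in I:|y_i-f_i|>\tau'\}
\]
has at most $\delta m$ elements. These are the corruptions that survive step 2.

Finally we analyze step 3. Let $v=\wh w-w^*$, and assume $v\ne0$. Apply Lemma~\ref{lem:small} to $Xv/\norm{v}_2$. By~\eqref{eq:count}, at least $|I|-(a+1)N=m-(a+b+2)N\ge N$ indices in $I$ have $|(Xv)_i|>\beta\norm{v}_2$. Together with the Cauchy--Schwarz inequality, this gives
\[
\norm{(Xv)_I}_1\ge\frac{\beta m}{B}\norm{v}_2,\qquad
\norm{(Xv)_J}_1\le\sqrt{\delta m}\,\norm{Xv}_2=\frac{\beta m}{4B}\norm{v}_2.
\]
The difference $|y_i-(X\wh w)_i|-|y_i-f_i|$ is at least $|(Xv)_i|-2\tau'$ for $i\in I\setminus J$, and at least $-|(Xv)_i|$ for $i\in J$. Summing over $I$ and using the optimality of $\wh w$,
\[
0\ge\norm{(Xv)_I}_1-2\norm{(Xv)_J}_1-2m\tau'\ge\frac{\beta m}{2B}\norm{v}_2-2m\tau'.
\]
Thus
\[
\norm{v}_2\le\frac{4B\tau'}{\beta}=\frac{4BC_2}{\beta^2}\Big(\frac{4B}{\beta}\Big)^{2/p}\tau\le(2/\kappa)^{C_B}\tau.\qedhere
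\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Put $s'=s+\lfloor\eps m/4\rfloor$ and $\tau=4\norm{d}_1/(\eps m)$. At most $\lfloor\eps m/4\rfloor$ entries of $d$ exceed $\tau$ in absolute value. So $|y_i-(Xw^*)_i|\le\tau$ for all but $s'$ indices, and $n+2s'\le(1-\eps/2)m$.

Let $B=\lceil28/\eps\rceil$, $N=2\lfloor m/(2B)\rfloor$ and $m'=BN$. For large $m$ we have $13N\le13\eps m/28$ and $m-m'<2B\le\eps m/28$. Hence $n+2s'+13N\le m'$. Apply Theorem~\ref{thm:quantile} with $m'$ and $s'$, taking $\cK$ from Fact~\ref{fact:spread} with $\gamma=1/B$. Append $m-m'$ zero rows, which the decoder ignores. Multiply the matrix by $\sqrt{m/m'}\ge1$ and divide the output of the decoder by the same factor. Then $X^TX=mI$, and the error is at most $(2/\kappa)^{C_B}\tau$. The two parts of Fact~\ref{fact:spread} give the randomized and the deterministic statement.
\end{proof}

\paragraph*{Finite precision.}
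The proof uses the minimizations in steps 1 and 3 only through their objective values. Solving them approximately therefore has the same effect as a small increase in $\tau$. It uses the intersections with $\cK$ only through their dimension and spread. A subspace within distance $\kappa/10$ of a $\kappa$-spread subspace is $\kappa/2$-spread, so the intersections may be found from the approximate projections of Lemma~\ref{lem:dim}.

\section{Sparse signals}\label{sec:sparse}

We compose Theorem~\ref{thm:dense} with a scheme for uncorrupted measurements. For the first value of $m_0$ this scheme is standard.

\begin{fact}[{\cite[Theorems 4.25, 6.13 and 9.27]{FR13}}]\label{fact:cs}
There are absolute constants $C_0,K_1,K_2$ with the following property. Let $m_0\ge C_0k\log(en/k)$, and let $\Psi\in\R^{m_0\times n}$ have i.i.d.\ $N(0,1/m_0)$ entries. With probability $1-O(e^{-\Omega(m_0)})$, every $k$-sparse $v$ has $\norm{\Psi v}_2\le2\norm{v}_2$, and all $w,w^*\in\R^n$ satisfy
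\[
\norm{w-w^*}_2\le\frac{K_1}{\sqrt k}\big(\norm{w}_1-\norm{w^*}_1+2\sigma_k(w^*)\big)+K_2\norm{\Psi(w-w^*)}_2.
\]
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We will find $\Psi\in\R^{m_0\times n}$ with $\norm{\Psi v}_2\le2\norm{v}_2$ for all $k$-sparse $v$, and a polynomial time map $z\mapsto\wh w$, such that for all $z$ and $w^*$,
\begin{equation}\label{eq:inner}
\norm{\wh w-w^*}_2\le O_\eps\big(\norm{z-\Psi w^*}_2+\sigma_k(w^*)/\sqrt k\big).
\end{equation}
This is enough. Let $X_1\in\R^{m\times m_0}$ be given by Theorem~\ref{thm:dense}, and put $X=X_1\Psi$. Then $\norm{Xv}_2=\sqrt m\norm{\Psi v}_2$. The decoder of $X_1$ returns $z$ with $\norm{z-\Psi w^*}_2\le O_\eps(\norm{d}_1/m)$, and~\eqref{eq:inner} gives~\eqref{eq:sparse}.

Suppose first that $m_0=\lceil C_0k\log(en/k)\rceil$. Take $\Psi$ from Fact~\ref{fact:cs}, and let $\wh w$ minimize $K_1\norm{w}_1/\sqrt k+K_2\norm{\Psi w-z}_2$. Comparing its objective value with that of $w^*$,
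\[
\frac{K_1}{\sqrt k}\big(\norm{\wh w}_1-\norm{w^*}_1\big)+K_2\norm{\Psi(\wh w-w^*)}_2\le2K_2\norm{z-\Psi w^*}_2.
\]
Now Fact~\ref{fact:cs} gives~\eqref{eq:inner}.

Suppose next that $m_0=\lceil2k+\eps n\rceil$. If $m_0\ge n$, let $\Psi$ be the identity padded with zero rows. Otherwise $(n-m_0)+2k\le(1-\eps)n$, so Theorem~\ref{thm:dense} provides $X_2\in\R^{n\times(n-m_0)}$ that tolerates $k$ corruptions. Let the rows of $\Psi$ be an orthonormal basis for the orthogonal complement of the range of $X_2$. Then $\Psi^T\Psi w^*=w^*+X_2x^*$ for some $x^*$. Let $w_k^*$ be a best $k$-sparse approximation to $w^*$, and let $r=\Psi^T(z-\Psi w^*)$. We have
\[
\Psi^Tz=X_2x^*+w_k^*+(w^*-w_k^*+r).
\]
This is an instance of~\eqref{eq:model} in which $w_k^*$ plays the role of the corruption. The decoder of $X_2$ returns $\wh x$ with
\[
\norm{X_2(\wh x-x^*)}_2=\sqrt n\,\norm{\wh x-x^*}_2\le O_\eps\big(\sigma_k(w^*)/\sqrt n+\norm{r}_2\big).
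\]
Output $\wh w=\Psi^Tz-X_2\wh x$. Then $\wh w-w^*=r-X_2(\wh x-x^*)$ and $\norm{r}_2=\norm{z-\Psi w^*}_2$, which proves~\eqref{eq:inner}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

The following bounds are standard, and we include them to show that our measurement counts are tight. They hold for every matrix and every decoder, whatever its running time.

\begin{theorem}
Suppose that $X\in\R^{m\times n}$ has a decoder that tolerates $s$ corruptions.
\begin{enumerate}
\item If it recovers every $w^*$ exactly when $d=0$, then $m\ge n+2s$.
\item If $2k\le n$ and it recovers every $k$-sparse $w^*$ exactly when $d=0$, then $m\ge2k+2s$.
\item If it satisfies~\eqref{eq:sparse} and $k$ is large enough in terms of $C$, then $m\ge\Omega_C(k\log(en/k))+2s$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V$ be the kernel of the first $\max\{m-2s,0\}$ rows of $X$. If $w-w'\in V$, then $X(w-w')$ has at most $2s$ nonzero entries. So $Xw+\zeta=Xw'+\zeta'$ for some $s$-sparse $\zeta$ and $\zeta'$, and the decoder must give the same answer for $w$ and $w'$.

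In case 1 this forces $V=\{0\}$. In case 2 it forces $V$ to contain no nonzero vector supported on the first $2k$ coordinates. Both bounds follow by counting dimensions. In case 3, take $w\in V$ and $w'=0$. The decoder must return $0$, so $\norm{w}_2\le C\norm{w}_1/\sqrt k$ for all $w\in V$. By the lower bound on the Gelfand widths of the $\ell_1$ ball (\cite{GG84}; see also~\cite[Chapter 10]{FR13}), such a subspace has codimension $\Omega_C(k\log(en/k))$ once $k$ is large enough in terms of $C$.
\end{proof}

\section*{Appendix}
\appendix

\section{Constructing the functions}\label{app:functions}

\begin{proof}[Proof of Lemma~\ref{lem:dim}]
We parametrize $L_a$ by the polynomial parts of its elements at the points $\infty$.

Consider tuples $r=(r_{v,\xi})$ of bounded holomorphic functions on the unit disc, one for each vertex $v$ and each $\xi\in\Xi$. They form a Banach space under the supremum norm. For such a tuple define
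\[
R_{v,\xi}(z)=r_{v^\xi,\xi}\Big(\frac{t}{z-\xi}\Big)-r_{v^\xi,\xi}(0)\qquad(|z-\xi|>t).
\]
By the Schwarz lemma, $|R_{v,\xi}(z)|\le2t\norm{r}/|z-\xi|$. Define a linear operator $Q$ by
\[
(Qr)_{v,\xi}(x)=\sum_{\xi'\ne\xi}R_{v,\xi'}(\xi+x).
\]
The points of $\Xi$ are at least $4$ apart. So the right side is holomorphic on $|x|<2$ and bounded there by $5t\norm{r}$. In particular $\norm{Q}\le5t\le1/2$.

Let $P=(P_v)$ be a tuple of real polynomials of degree at most $a$, and put $\widetilde P_{v,\xi}(x)=P_v(\xi+x)$. The equation $r=\widetilde P+Qr$ has the unique solution $r=\sum_{j\ge0}Q^j\widetilde P$. With this $r$, set
\begin{equation}\label{eq:fv}
f_v=P_v+\sum_{\xi\in\Xi}R_{v,\xi}.
\end{equation}
Each $f_v$ is holomorphic on $\Omega\setminus\{\infty\}$, and its polynomial part at $\infty$ is $P_v$. Since $t$ is real and $v^{\bar\xi}=v^\xi$, the operator $Q$ preserves the symmetry $r_{v,\bar\xi}(\bar x)=\overline{r_{v,\xi}(x)}$. Hence $f_v(\bar z)=\overline{f_v(z)}$. For $t<|x|<1$ and $v'=v^\xi$,
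\begin{align*}
f_v(\xi+x)&=r_{v,\xi}(x)+r_{v',\xi}(t/x)-r_{v',\xi}(0),\\
f_{v'}(\xi+t/x)&=r_{v',\xi}(t/x)+r_{v,\xi}(x)-r_{v,\xi}(0).
\end{align*}
So the $f_v$ agree under the identification~\eqref{eq:sew} exactly when
\begin{equation}\label{eq:match}
r_{v,\xi}(0)=r_{v^\xi,\xi}(0)\qquad\text{for all }v,\xi.
\end{equation}
By the symmetry, it is enough to impose this for $\xi$ in the upper half plane. That is one complex equation for each of the $3N/2$ edges. We write these as $F_tP=0$, where $F_t:\R^{(a+1)N}\to\R^{3N}$ is linear.

Conversely, every $f\in L_a$ arises in this way. By the Laurent decomposition, $f_v$ is the sum of a real polynomial $P_v$ and six functions $R_{v,\xi}$, where $R_{v,\xi}$ is holomorphic on $|z-\xi|>t$ and vanishes at $\infty$. The function $r_{v,\xi}(x)=(f_v-R_{v,\xi})(\xi+x)$ extends holomorphically to $|x|<3$. Compare the Laurent series of the two sides of $f_v(\xi+x)=f_{v^\xi}(\xi+t/x)$. The negative powers show that $R_{v,\xi}$ is given by the formula above, so that $r=\widetilde P+Qr$. The constant terms give~\eqref{eq:match}.

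Let $E_tP\in\R^m$ be the vector of values of~\eqref{eq:fv} at the sample points. We have shown that
\[
\cC_a=E_t(\ker F_t).
\]
Let $E_0$ and $F_0$ be the maps obtained by replacing $f_v$ with $P_v$ and $r$ with $\widetilde P$. Use the $\ell_\infty$ norm on coefficients and on values. Then $\norm{E_t-E_0}$ and $\norm{F_t-F_0}$ are $O_B(t)$, uniformly in $N$. Since $a<B$, interpolation on each sheet gives a left inverse of $E_0$ of norm $O_B(1)$. The map $F_0$ has a right inverse of norm $O(1)$. To see this, set $P_v=0$ on one side of the bipartite graph. On the other side, use the real polynomial of degree at most $5$ with the required values at $4\ii$, $8\ii$ and $12\ii$.

We now fix $t$ small enough, in terms of $B$, that $E_t$ has a left inverse and $F_t$ has a right inverse, both of norm $O_B(1)$, for every $5\le a<B$. Then $\dim\cC_a=(a+1)N-3N=(a-2)N$. Moreover, both matrices have full rank, and their singular values lie between $1/\mathrm{poly}(m)$ and $\mathrm{poly}(m)$. So the projection onto $\cC_a$ can be computed to within $2^{-L}$ from their entries to $L'=L+O(\log m)$ bits. To compute the entries, keep $O_B(L')$ terms of $\sum_jQ^j\widetilde P$, and $O_B(L')$ Taylor coefficients of each function. This suffices because $\norm{Q}\le1/2$ and every function in the range of $Q$ is bounded on the disc of radius $2$.
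\end{proof}

\section{The Poincar\'e inequality}\label{app:poincare}

\begin{proof}[Proof of Lemma~\ref{lem:poincare}]
Let $x_v=\int T\,dA_v$, and let $\cD_v$ be the Dirichlet energy of $T$ on $\Omega_v$. Each point of $M$ lies in at most two sheets, so $\sum_v\cD_v\le2\cD(T)$. The set $\Omega$ is a fixed connected domain in the sphere with smooth boundary. The classical Poincar\'e inequality on $\Omega$ therefore gives
\begin{equation}\label{eq:local}
\int(T-x_v)^2\,dA_v\lesssim\cD_v.
\end{equation}
For an edge $vv'$, the two sheets share an annulus. On it the measures $A_v$ and $A_{v'}$ are comparable, and each has mass at least a constant. Integrate the inequality $(x_v-x_{v'})^2\le2(T-x_v)^2+2(T-x_{v'})^2$ over this annulus. By~\eqref{eq:local},
\[
(x_v-x_{v'})^2\lesssim\cD_v+\cD_{v'}.
\]
Let $\bar x$ be the mean of the $x_v$. Fact~\ref{fact:graph} now gives $\sum_v(x_v-\bar x)^2\lesssim\cD(T)$. Combining this with~\eqref{eq:local},
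\[
\int(T-\bar x)^2\,dA=\sum_v\Big(\int(T-x_v)^2\,dA_v+(x_v-\bar x)^2\Big)\lesssim\cD(T).
\]
Since $T$ vanishes on a set of measure at least $N/2$, the left side is at least $N\bar x^2/2$. Hence
\[
\int T^2\,dA=\int(T-\bar x)^2\,dA+N\bar x^2\le3\int(T-\bar x)^2\,dA\lesssim\cD(T).\qedhere
\]
\end{proof}

\end{document}
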